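\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\NN}{\mathsf N}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Approximation constants of Lipschitz-free spaces]
{Dimension and approximation constants in Lipschitz-free spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 46B28; Secondary 46B20, 46B80}

\begin{abstract}
We prove that the Lipschitz-free space over a proper metric space of Hausdorff
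dimension at most $s$, where $s\ge1$, has the $s$-bounded approximation
property. Over a doubling subset of a Hilbert space it has the metric
approximation property, and over a subset of an $N$-dimensional normed space it
has the $\sqrt N$-bounded approximation property. We also show that the order
$\sqrt N$ is attained by compact subsets of $\ell_\infty^N$, which answers a
question of Godefroy in the negative.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,d)$ be a metric space with a base point $0$. We write $\Lip(f)$ for the
Lipschitz constant of a map $f$ defined on $M$, and $\Lip_0(M)$ for the Banach
space of Lipschitz functions $f:M\to\R$ with $f(0)=0$, normed by $\Lip(f)$. The
evaluations $\delta(x)$, $x\in M$, form an isometric copy of $M$ in
$\Lip_0(M)^*$. Their closed linear span is the \emph{Lipschitz-free space}
$\F(M)$. Every Lipschitz map $f$ from $M$ to a Banach space with $f(0)=0$ is of
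the form $T\circ\delta$ for a unique operator $T$ on $\F(M)$, and
$\|T\|=\Lip(f)$. If $0\in K\subset M$, then $\F(K)$ is isometrically a subspace
of $\F(M)$, and it is the whole space when $K$ is dense. We refer to \cite{W}
and \cite{G} for these facts. All Banach spaces will be real.

Godefroy and Kalton \cite{GK} proved that the free space over a
finite-dimensional normed space has the metric approximation property (MAP),
while Godefroy and Ozawa \cite{GO} found a compact metric space whose free space
fails the approximation property. Between these two results lies the theorem of
Lancien and Perneck\'a \cite{LP}: if $M$ is doubling with constant $D(M)$, then
$\F(M)$ has the bounded approximation property (BAP) with constant
$C(1+\log D(M))$. For subsets of the Euclidean space $\R^N$ they obtained the
constant $C\sqrt N$. Their proof uses the extension operators of Lee and Naor
\cite{LN}, and the same scheme gives the BAP for spaces of finite Nagata
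dimension (see \cite{LS} and \cite{JPPQ}).

These results left open whether the constants need to exceed $1$ at all.
Godefroy asked in \cite[Problem 6.4]{G} whether $\F(M)$ has the MAP for every
closed subset $M$ of a finite-dimensional normed space. The answer is positive
for a class of sets containing the compact convex ones \cite{PS}, for closed
$C^1$-submanifolds \cite{ST}, and for compact purely $1$-unrectifiable sets,
whose free spaces are separable duals \cite{AGPP}. To our knowledge the general
case was open even for the Euclidean norm.

The purpose of this paper is to relate the approximation constant of $\F(M)$ to
the dimension of $M$. In Section 2 we remove the doubling assumption from the
theorem of Lancien and Perneck\'a. We show that if $M$ is proper and of finite
Hausdorff dimension, then $\F(M)$ has the $\max\{1,\dim_HM\}$-BAP
(Theorem \ref{hausdorff}). In Section 3 we replace the dimension by a projection
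constant for doubling subsets of a Banach space with the Radon--Nikod\'ym
property (Theorem \ref{rnp}). This gives the constant $\sqrt{\log_2D(M)}$ for
these sets, the constant $\sqrt N$ for subsets of any $N$-dimensional normed
space, and the MAP for all doubling subsets of a Hilbert space. So Godefroy's
question has a positive answer for the Euclidean norm.

For general norms the answer is negative. In Section 4 we build a compact subset
of $\ell_\infty^N$ whose free space has approximation constant at least
$c\sqrt N$ (Theorem \ref{lower}). Therefore the orders $\sqrt N$ and
$\sqrt{\log D(M)}$ of Section 3 are optimal. The construction combines a variant
of Davie's space \cite{Dv} with a method from the recent solution of the
Lang--Plaut problem \cite{O1}. We do not determine the optimal order for
arbitrary doubling metric spaces, where our results place it between
$\sqrt{\log D}$ and $\log D$.

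\section{Bounded approximation property and Hausdorff dimension}

A Banach space has the \emph{$\lambda$-BAP} if its identity can be approximated,
uniformly on compact sets, by finite-rank operators of norm at most $\lambda$.
The MAP is the $1$-BAP. It is enough to approximate on the finite subsets of a
set with dense span and, by rescaling, to do so with operators of norm at most
$\lambda+\eps$ for every $\eps>0$. We say that a map with values in a Banach
space has \emph{finite rank} if its range spans a finite-dimensional subspace.
A metric space is \emph{proper} if its closed balls $B(x,r)$ are compact. If
$B=B(x,r)$, then $tB$ stands for $B(x,tr)$.

\begin{Theorem}\label{hausdorff}
Let $M$ be a pointed proper metric space of finite Hausdorff dimension. Then
$\F(M)$ has the $\max\{1,\dim_HM\}$-BAP.
\end{Theorem}

We shall use two standard lemmas, both here and in the next section. The first
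is a logarithmic cut-off in the spirit of \cite{K}.

\begin{Lemma}\label{balls}
Let $\lambda\ge1$. Assume that for every closed ball $K$ of $M$ centred at $0$
and every $\eps>0$ there is a finite-rank map $G:K\to\F(K)$ with
$\Lip(G)\le\lambda+\eps$ and $\|G-\delta\|\le\eps$ on $K$. Then $\F(M)$ has the
$\lambda$-BAP.
\end{Lemma}

\begin{proof}
Fix $R,k,\eps>0$, take $G$ for $K=B(0,Re^k)$ and put $G_0=G-G(0)$. Let
$\psi(x)$ be the point of $[0,1]$ nearest to $1-k^{-1}\log(d(x,0)/R)$, with
$\psi(0)=1$. If $d(x,0)\le d(y,0)$, then
$|\psi(x)-\psi(y)|\,d(x,0)\le d(x,y)/k$. Since
$\|G_0(x)\|\le(\lambda+\eps)d(x,0)$, the map $\psi G_0$, extended by zero, is
$(1+1/k)(\lambda+\eps)$-Lipschitz on $M$. It has finite rank and is within
$2\eps$ of $\delta$ on $B(0,R)$. The linearizations of these maps are the
required operators.
\end{proof}

\begin{Lemma}\label{minimax}
Let $\Omega$ be a compact Hausdorff space and $\mathcal C$ a convex subset of
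$C(\Omega)$. If for every Radon probability $\mu$ on $\Omega$ there is
$g\in\mathcal C$ with $\int g\,d\mu<\lambda$, then some $g\in\mathcal C$
satisfies $\max g<\lambda$.
\end{Lemma}

\begin{proof}
Otherwise a nonzero measure separates $\mathcal C$ from the open convex set
$\{f:\max f<\lambda\}$. It may be normalized to be a probability, and then it
contradicts the assumption.
\end{proof}

Lemma \ref{minimax} allows us to deal with one measure at a time. Given the
measure, we shall collapse to their centres small balls around which it grows
slowly. This way of choosing balls is related to the region-growing technique
of Leighton and Rao \cite{LR}.

\begin{proof}[Proof of Theorem \ref{hausdorff}]
By Lemma \ref{balls} we may assume that $M$ is compact. We identify $M$ with
$\delta(M)$ and denote by $K$ its closed convex hull in $\F(M)$, which is
compact. Balls are taken in $K$. For a Lipschitz map $G$ on $K$ put
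$$\lip G(x)=\limsup_{y\to x}\frac{\|G(y)-G(x)\|}{\|y-x\|}.$$
Since $K$ is convex, $\Lip(G)=\sup\lip G$. If $\theta:K\to[0,1]$ and
$H:K\to\F(M)$ are Lipschitz and $y$ is a fixed vector, then
\begin{equation}\label{leibniz}
\lip\big(\theta y+(1-\theta)H\big)\le(1-\theta)\lip H+\|y-H\|\lip\theta .
\end{equation}

Fix $s>\max\{1,\dim_HM\}$ and $\eps>0$. Let $\mathcal C$ be the set of all
$g\in C(K)$ such that $g\ge\lip G$ for some Lipschitz map $G:K\to\F(M)$ which
has finite rank on $M$ and satisfies $\|G(x)-x\|\le\eps$ on $K$. This set is
convex. By Lemmas \ref{balls} and \ref{minimax} it suffices to prove that
$\inf_{g\in\mathcal C}\int g\,d\mu_0\le s$ for every probability $\mu_0$ on
$K$. So we fix $\mu_0$ and $0<\eta<1$.

Since $\mathcal H^s(M)=0$, for each $k\in\N$ we can cover $M$ by nonempty sets
$A_{k,i}\subset M$ with $\diam A_{k,i}\le t_{k,i}$, where $t_{k,i}>0$ and
$\sum_it_{k,i}^s\le\eta4^{-k}$. Let $\mu$ be obtained by adding to $\mu_0$ a
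mass $2^kt_{k,i}^s$ at one point of each $A_{k,i}$. Then $\mu(K)\le1+\eta$ and,
for every $z\in M$, the function $r\mapsto r^{-s}\mu(B(z,r))$ is unbounded near
$0$. It is also upper semicontinuous and tends to $0$ at infinity. By maximizing
it on half-lines $[r_0,\infty)$ we see that every $z\in M$ is the centre of
arbitrarily small balls $B$ with
\begin{equation}\label{good}
\mu(B)>0\quad\text{and}\quad\mu(tB)\le t^s\mu(B)\ \text{ for all }t\ge1 .
\end{equation}
We call such balls \emph{good}.

Vitali's covering lemma (see \cite[Chapter 1]{H}) provides a sequence of good
balls $B_j=B(z_j,r_j)$ with $r_j\le\eps/2$, such that the balls
$B_j'=(1+\eta)B_j$ are disjoint and
$M\setminus\bigcup_{j\le k}B_j'\subset\bigcup_{j>k}5B_j'$ for all $k$. By
\eqref{good} the series $\sum\mu(5B_j')$ converges. So we can keep only finitely
many of these balls and have $\mu(M\setminus\bigcup B_j')<\eta$. Choose a $C^1$
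function $\psi:[0,\infty)\to[0,1]$ which equals $1$ on a neighbourhood of
$[0,1]$, vanishes on $[1+\eta,\infty)$ and satisfies $|\psi'|\le(1+\eta)/\eta$.
Put $\chi_j(x)=\psi(\|x-z_j\|/r_j)$. Let $Q$ be the compact set obtained by
removing from $M$ the interiors of the sets $\{\chi_j=1\}$. It is disjoint from
the balls $B_j$, so by \eqref{good} it has an open neighbourhood $U$ in $K$ with
$$\mu(U)\le2\eta+\big((1+\eta)^s-1\big)(1+\eta).$$

We next treat the remainder $Q$. By compactness it is covered by finitely many
good balls contained in $U$, of radii at most $\frac\eta4\min_jr_j$. Among them
we select disjoint balls $C_i=B(y_i,\rho_i)$, with
$\rho_1\ge\dots\ge\rho_l$, such that the balls $3C_i$ cover $Q$. Let
$\theta:[0,\infty)\to[0,1]$ be a $C^1$ function equal to $1$ on $[0,3]$ and to
$0$ on $[4,\infty)$, with $|\theta'|\le2$. Put
$\theta_i(x)=\theta(\|x-y_i\|/\rho_i)$ and define
$$H_{l+1}(x)=x,\qquad H_i=\theta_iy_i+(1-\theta_i)H_{i+1},\qquad H=H_1 .$$
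A downward induction gives $\|H_i(x)-x\|\le4\rho_i$. Hence
$\|y_i-H_{i+1}\|\le8\rho_i$ on $4C_i$, and \eqref{leibniz} yields
$\lip H\le1+h$, where
$$h(x)=8\sum_i\big|\theta'(\|x-y_i\|/\rho_i)\big|,\qquad
\int h\,d\mu\le16\sum_i\mu(4C_i)\le16\cdot4^s\mu(U).$$
Moreover $H(Q)$ lies in the convex hull of the points $y_i$.

Finally, set $G=\sum_j\chi_jz_j+(1-\sum_j\chi_j)H$. At each point of $M$ either
some $\chi_j$ equals $1$ or the point belongs to $Q$, so $G$ has finite rank on
$M$. Also $\|G(x)-x\|\le\eps$ on $K$. Since $\|z_j-H\|\le(1+2\eta)r_j$ on
$B_j'$, inequality \eqref{leibniz} shows that $\lip G$ is bounded by the
continuous function
$$g(x)=\Big(1-\sum_j\chi_j(x)\Big)\big(1+h(x)\big)
+(1+2\eta)\sum_j\big|\psi'(\|x-z_j\|/r_j)\big| .$$
The $j$th term of the last sum vanishes outside $B_j'\setminus B_j$. Put
$c_\eta=(1+2\eta)(1+\eta)\big((1+\eta)^s-1\big)/\eta\ge1$. Using \eqref{good}
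once more we get
\begin{align*}
\int g\,d\mu_0&\le\mu\Big(K\setminus\bigcup_jB_j\Big)+c_\eta\sum_j\mu(B_j)
+\int h\,d\mu\\
&\le c_\eta(1+\eta)+16\cdot4^s\mu(U).
\end{align*}
The right-hand side tends to $s$ as $\eta\to0$, and the proof is complete.
\end{proof}

The \emph{doubling constant} $D(M)$ is the least number of open balls of radius
$r/2$ that always suffices to cover an open ball of radius $r$ in $M$. The
\emph{Assouad dimension} $\dim_AM$ is the infimum of all $s$ for which there is
$C$ such that, for $0<\eta<1$, every $\eta r$-separated subset of a ball of
radius $r$ has at most $C\eta^{-s}$ points. If $M$ is doubling, then its
completion $\overline M$ is proper and
$\dim_H\overline M\le\dim_A\overline M=\dim_AM\le\log_2D(M)$ (see
\cite[Chapter 10]{H}). We thus obtain the following form of the main result of
\cite{LP}.

\begin{Corollary}\label{doubling}
If $M$ is a pointed doubling metric space, then $\F(M)$ has the
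$\max\{1,\dim_H\overline M\}$-BAP, and in particular the
$\max\{1,\log_2D(M)\}$-BAP.
\end{Corollary}

\noindent{\bf Remarks.}

1) By Theorem \ref{hausdorff}, $\F(M)$ has the MAP whenever $M$ is proper and
$\dim_HM\le1$. For countable proper spaces this is a theorem of Dalet \cite{Da}.

2) Properness cannot be omitted, since there is a countable uniformly discrete
metric space whose free space fails the BAP \cite{O2}.

\section{Metric approximation property and projection constants}

A Banach space $X$ has the \emph{Radon--Nikod\'ym property} (RNP) if every
$X$-valued measure of bounded variation which is absolutely continuous with
respect to a finite measure $\mu$ has a density in $L_1(\mu;X)$. Reflexive
spaces have this property, and it passes to closed subspaces \cite{DU}. For
$n\in\N$ let $p_n(X)\ge1$ be the infimum of all $p\ge1$ such that every subspace
of $X$ of dimension at most $n$ is the range of a projection of norm at most
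$p$. The theorem of Kadec and Snobar \cite{KS} states that $p_n(X)\le\sqrt n$.

\begin{Theorem}\label{rnp}
Let $X$ be a Banach space with the RNP, let $n\in\N$ and let $M$ be a subset of
$X$ with $\dim_AM<n+1$. Then $\F(M)$ has the $p_n(X)$-BAP.
\end{Theorem}

Since $p_n(X)=1$ when $X$ is a Hilbert space or $\dim X\le2$, we deduce the
following.

\begin{Corollary}\label{hilbert}\mbox{}

\noindent{\rm(i)} The free space over a doubling subset of a Hilbert space has
the MAP. This applies to every subset of the Euclidean space $\R^N$.

\noindent{\rm(ii)} The free space over a subset of an $N$-dimensional normed
space has the $\sqrt N$-BAP, and it has the MAP if $N\le2$.

\noindent{\rm(iii)} The free space over a doubling subset $M$ of a space with
the RNP has the $\max\{1,\sqrt{\log_2D(M)}\}$-BAP.
\end{Corollary}

Here is the idea of the proof. To a measure on $M$ we attach tangent spaces
$V(x)\subset X$ of dimension at most $n$. Averaging $\delta$ along $V(x)$
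produces a smooth map whose derivative has norm close to $1$ on $V(x)$. The
derivative in the transverse directions can then be cancelled by a uniformly
small perturbation, at the cost of a projection onto $V(x)$. These tangent
spaces are a variant of those of Bouchitt\'e, Buttazzo and Seppecher \cite{BBS},
and are related to the decomposability bundle of Alberti and Marchese \cite{AM}
and to Weaver's derivations \cite{W}. For the latter, a bound by the Assouad
dimension was proved by Schioppa \cite{Sc}. We give a direct construction.

\subsection{Notation and tangency Lemma}

In view of Lemma \ref{balls} we may assume that $M$ is compact and has at least
two points. Passing to a subspace does not increase $p_n(X)$, so we may also
assume that $X$ is separable, and thus a subspace of $C[0,1]$. We put
$p=p_n(X)$ and denote by $K$ the closed convex hull of $M$ in $X$.

A map on $X$ will be called \emph{smooth} if it is continuously Fr\'echet
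differentiable and has finite rank. By the Stone--Weierstrass theorem, smooth
functions are dense in $C(M)$, and smooth maps $X\to X$ are dense in
$L_1(\mu;X)$ for every finite measure $\mu$ on $M$. We also need the following
fact.

\smallskip\noindent(S) \emph{Let $f$ be a Lipschitz map from $C[0,1]$ to a
Banach space. For every compact $K'\subset X$ and $\tau>0$ there is a smooth
map $f'$ with $\|f'-f\|\le\tau$ and $\|Df'\|\le\Lip(f)+1$ on $K'$.}

\smallskip\noindent To see this, compose $f$ with a projection of large rank
from a monotone basis of $C[0,1]$, mollify on the range of this projection, and
replace the convolution integral by a sufficiently fine finite Riemann sum.

Let $\Omega$ be the closure in $M\times M\times(B_{X^{**}},w^*)$ of the set of
triples $\big(x,y,\frac{x-y}{\|x-y\|}\big)$ with $x\ne y$, and let $\Omega_0$ be
the part of $\Omega$ where $x=y$. Finite-rank operators on $X$ are applied to
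$v\in X^{**}$ through their second adjoints. For smooth $G$ the map
$$\Phi G(x,y,v)=\Big(\int_0^1DG\big(y+s(x-y)\big)\,ds\Big)v$$
is continuous on $\Omega$. It equals $(G(x)-G(y))/\|x-y\|$ outside $\Omega_0$
and $DG(x)v$ on $\Omega_0$, and $\max\|\Phi G\|=\Lip(G|_M)$.

Fix a Radon probability $\nu$ on $\Omega$. Let $\nu_0$ be its restriction to
$\Omega_0$ and $\mu$ the image of $\nu_0$ under $(x,x,v)\mapsto x$. A sequence
$(\phi_k)$ of real smooth functions is \emph{null} if $\phi_k\to0$ uniformly on
$M$ and $\sup_k\Lip(\phi_k|_M)<\infty$. Let $\mathcal N\subset L_2(\nu_0)$ be
the linear space of all weak limits of sequences $(\Phi\phi_k)$ with $(\phi_k)$
null. By Mazur's lemma these limits may be taken in norm. Put
$\mathcal W=\mathcal N^\perp$. By weak compactness,
\begin{equation}\label{null}
\int h\,\Phi\phi_k\,d\nu_0\to0\qquad
\text{if }h\in\mathcal W\text{ and }(\phi_k)\text{ is null.}
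\end{equation}
If $\chi$ is a smooth function and $(\phi_k)$ is null, then $(\chi\phi_k)$ is
null and $\Phi(\chi\phi_k)=\chi\Phi\phi_k+\phi_k\Phi\chi$ on $\Omega_0$. It
follows by approximation that $\overline{\mathcal N}$ and $\mathcal W$ are
invariant under multiplication by bounded Borel functions of $x$.

Let $h\in\mathcal W$ and let $A\subset M$ be a Borel set. A weak$^*$-null
sequence in $X^*$ is null in our sense, so by \eqref{null} the functional
$x^*\mapsto\int1_A(x)\,h\,v(x^*)\,d\nu_0$ is sequentially weak$^*$-continuous.
As $X$ is separable, it is given by an element of $X$, of norm at most
$\int1_A|h|\,d\nu_0$. This defines an $X$-valued measure, and the RNP provides
its density $w_h\in L_1(\mu;X)$. Thus
\begin{equation}\label{field}
\int h\,v(\xi(x))\,d\nu_0=\int\xi(x)\big(w_h(x)\big)\,d\mu
\end{equation}
for simple, and hence for bounded strongly measurable, maps $\xi:M\to X^*$. Let
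$\mathcal V$ be the closure of $\{w_h:h\in\mathcal W\}$ in $L_1(\mu;X)$. It is a
subspace invariant under multiplication by $L_\infty(\mu)$.

\begin{Lemma}\label{tangent}
For every $w\in\mathcal V$,
$$\lim_{t\to0^+}\frac1t\int d\big(x+tw(x),M\big)\,d\mu(x)=0 .$$
\end{Lemma}

\begin{proof}
We may assume that $w=w_h$. Given $\eta>0$, take a smooth $u:X\to X$ with
$\int\|u-w\|\,d\mu\le\eta$. For $0<t<1$, use (S) to find a smooth $g_t$ with
$|g_t-d(\cdot,M)|\le t^2$ and $\|Dg_t\|\le2$ on the compact set
$\{x+su(x):x\in K,\ 0\le s\le1\}$. Put $\phi_t(x)=\int_0^1g_t(x+stu(x))\,ds$.
Then $\phi_t\to0$ uniformly on $M$ and, uniformly on $K$,
$$D\phi_t(x)=\int_0^1Dg_t\big(x+stu(x)\big)\,ds+O(t).$$
In particular $\|D\phi_t\|\le3$ on $K$ for small $t$, so
$\int D\phi_t(x)w(x)\,d\mu\to0$ by \eqref{null} and \eqref{field}. On the other
hand, uniformly for $x\in M$,
$$D\phi_t(x)u(x)=\frac{g_t(x+tu(x))-g_t(x)}t+O(t)=\frac{d(x+tu(x),M)}t+O(t).$$
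Therefore $\limsup_{t\to0^+}t^{-1}\int d(x+tu(x),M)\,d\mu\le3\eta$. The same
bound holds for $w$ with $4\eta$ in place of $3\eta$.
\end{proof}

Choose a dense sequence $(\tilde w_l)$ in $\mathcal V$ and let $V(x)$ be the
linear span of the vectors $\tilde w_l(x)$.

\begin{Lemma}\label{fibres}
We have $\dim V(x)\le n$ almost everywhere. Every $w\in\mathcal V$ satisfies
$w(x)\in V(x)$ almost everywhere, and every bounded measurable map with this
property belongs to $\mathcal V$.
\end{Lemma}

\begin{proof}
Apply Lemma \ref{tangent} to the rational combinations of the $\tilde w_l$ and
diagonalize. We get $t_k\to0$ such that, for almost every $x$,
$d(x+t_kv,M)/t_k\to0$ for all $v\in V(x)$. Suppose that $\dim V(x)>n$ at such a
point. For each $0<\eta<1$ the unit ball of $V(x)$ contains a finite
$\eta$-separated set with at least $\eta^{-n-1}$ points. For large $k$ it gives
an $\eta t_k/2$-separated subset of $M\cap B(x,2t_k)$ of the same cardinality.
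This contradicts $\dim_AM<n+1$. The second assertion follows by density, since
$V(x)$ is closed. For the third, split $M$ into countably many sets on each of
which the given map is a finite combination of the $\tilde w_l$ with bounded
coefficients.
\end{proof}

\subsection{Proof of Theorem \ref{rnp}}

Fix $\eps>0$. We apply Lemma \ref{minimax} to the convex set of continuous
functions on $\Omega$ which majorize $\|\Phi G\|$ for some smooth
$G:X\to\F(M)$ with $\|G-\delta\|\le\eps$ on $M$. It is then enough to find, for
the measure $\nu$ fixed above, such maps $G$ with $\int\|\Phi G\|\,d\nu$ at most
$p$ plus an arbitrarily small error.

Let $0<\eta<1$, and let $\eta'>0$ be small enough in terms of $\eta$ and $p$. Up
to a null set, $M$ is the union of countably many disjoint Borel sets $A$, on
each of which a fixed finite subfamily of $(\tilde w_l)$ gives a basis of
$V(x)$. Since $X$ is separable, we may refine this partition so that on $A$ the
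basis stays close to a fixed basis of a fixed subspace $V_A$. More precisely, we
require that the linear map $J(x):V_A\to V(x)$ matching the two bases satisfies
$\|J(x)v-v\|\le\eta'\|v\|$. Let $P_A$ be a projection from $X$ onto $V_A$ of
norm at most $p+\eta'$. Then
$$P(x)=J(x)\big(P_AJ(x)\big)^{-1}P_A\qquad(x\in A)$$
is a projection onto $V(x)$ with $\|P(x)\|\le p+\eta$, and $x\mapsto P(x)$ is
strongly measurable for the operator norm. Next we transport a fine net of the
unit ball of $V_A$ by $(1+\eta')^{-1}J(x)$. Its cardinality can be bounded
independently of $A$. We obtain $w_1,\dots,w_m\in\mathcal V$ such that, almost
everywhere, the vectors $w_i(x)$ lie in the unit ball of $V(x)$ and form an
$\eta$-net of it.

Choose smooth maps $u_i:X\to X$ with $\sum_i\int\|u_i-w_i\|\,d\mu\le\eta/m$, and
put $u_s=\sum_is_iu_i$ for $s\in[0,1]^m$. By Lemma \ref{tangent}, for each $s$,
\begin{equation}\label{near}
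\limsup_{t\to0^+}\frac1t\int d\big(x+tu_s(x),M\big)\,d\mu\le\frac\eta m .
\end{equation}

Lee and Naor \cite{LN} proved that a Lipschitz map from a doubling subset of a
metric space into a Banach space has a Lipschitz extension to the whole space.
So $\delta$ extends to an $L$-Lipschitz map $F:C[0,1]\to\F(M)$, where $L\ge1$
depends only on $M$. As $F$ is isometric on $M$,
\begin{equation}\label{almost}
\|F(a)-F(b)\|\le\|a-b\|+2L\big(d(a,M)+d(b,M)\big).
\end{equation}
For $0<t<1$, use (S) to find a smooth $f_t$ with $\|f_t-F\|\le t^2$ and
$\|Df_t\|\le L+1$ on $\{x+u_s(x):x\in K,\ s\in[0,1]^m\}$. Define
$$G_t(x)=\int_{[0,1]^m}f_t\big(x+tu_s(x)\big)\,ds .$$
Then $G_t$ is smooth, $G_t\to\delta$ uniformly on $M$ and, uniformly on $K$,
$$DG_t(x)=\int_{[0,1]^m}Df_t\big(x+tu_s(x)\big)\,ds+O(t).$$
In particular $\|DG_t\|\le L+2$ on $K$ for small $t$. By dominated convergence,
\begin{equation}\label{off}
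\int_{\Omega\setminus\Omega_0}\|\Phi G_t\|\,d\nu\longrightarrow1-\mu(M).
\end{equation}

Denote by $s^+$ and $s^-$ the points obtained from $s$ by changing $s_i$ to $1$
and to $0$ respectively. Integrating in $s_i$ we get, uniformly on $M$,
$$DG_t(x)u_i(x)=\frac1t\int_{[0,1]^m}
\Big(F\big(x+tu_{s^+}(x)\big)-F\big(x+tu_{s^-}(x)\big)\Big)\,ds+O(t).$$
Hence \eqref{almost}, \eqref{near} and Fatou's lemma give
$\|DG_t(x)u_i(x)\|\le\|u_i(x)\|+e_{i,t}(x)$, where $e_{i,t}\ge0$ and
$\limsup_{t\to0^+}\int e_{i,t}\,d\mu\le4L\eta/m$. Since the $w_i(x)$ form an
$\eta$-net, for small $t$
$$\big\|DG_t(x)|_{V(x)}\big\|\le1+(L+2)\eta
+\sum_{i=1}^m\Big(e_{i,t}(x)+(L+3)\|u_i(x)-w_i(x)\|\Big).$$
Consequently
\begin{equation}\label{along}
\limsup_{t\to0^+}\int\big\|DG_t(x)|_{V(x)}\big\|\,d\mu\le\mu(M)+11L\eta .
\end{equation}

It remains to cancel the transverse part of the derivative. Fix $t$, let $E$ be
a finite-dimensional space containing the range of $G_t$, and define on
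$\Omega_0$
$$\Theta(x,x,v)=\big[DG_t(x)\big(I-P(x)\big)\big]v\in E .$$
Let $e^*\in E^*$ and $h\in\mathcal W$. Since $P(x)w_h(x)=w_h(x)$, formula
\eqref{field} shows that $\int h\,e^*(\Theta)\,d\nu_0=0$. So the coordinates of
$\Theta$ belong to $\mathcal W^\perp=\overline{\mathcal N}$. Therefore there are
smooth maps $\psi_k:X\to E$, whose coordinates form null sequences, such that
$\limsup_k\int\|\Phi\psi_k-\Theta\|\,d\nu_0\le\eta$. Outside $\Omega_0$ the maps
$\Phi\psi_k$ tend to $0$ pointwise and boundedly, while on $\Omega_0$ we have
$\Phi G_t-\Theta=[DG_t(x)P(x)]v$. Thus
\begin{multline*}
\limsup_k\int\|\Phi(G_t-\psi_k)\|\,d\nu\\
\le\int_{\Omega\setminus\Omega_0}\|\Phi G_t\|\,d\nu
+(p+\eta)\int\big\|DG_t(x)|_{V(x)}\big\|\,d\mu+\eta .
\end{multline*}
By \eqref{off} and \eqref{along}, for small $t$ the right-hand side is at most
$(p+\eta)(1+11L\eta)+2\eta$. For small $t$ and then large $k$, the map
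$G_t-\psi_k$ is also within $\eps$ of $\delta$ on $M$. Since $\eta$ is
arbitrary, Theorem \ref{rnp} is proved.\qed

\section{Failure of the metric approximation property for subsets of
$\ell_\infty^N$}

We denote by $\ell_\infty^N$ the space $\R^N$ with the maximum norm. We now show
that Corollary \ref{hilbert} is optimal.

\begin{Theorem}\label{lower}
There is $c>0$ such that, for every $N\in\N$, the space $\ell_\infty^N$ contains
a compact set $M$ for which $\F(M)$ fails the $\lambda$-BAP whenever
$\lambda<c\sqrt N$.
\end{Theorem}

The proof has two ingredients. The first is a Banach space $W$ with a small
subspace $V$ that cannot be fixed by any finite-rank operator of small norm. The
second is a subset of $\R^4$ which encodes the infinite-dimensional space $W/V$,
in the sense that Lipschitz maps of finite rank on this set give rise to linear
operators on $W/V$. The set $M$ will be a union of copies of a ball of $V$,
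indexed by this subset of $\R^4$.

\subsection{A quantitative form of Davie's example}

We follow the construction of Davie \cite{Dv}. Random signs would lose a
logarithmic factor, so we use Spencer's theorem \cite{Sp} instead. It states
that there is $\kappa\ge1$ such that, for every matrix $(a_{ij})$ with entries
in $[-1,1]$ and with at most $m$ rows and $m$ columns, some choice of signs
$\eps_j$ gives $\max_i|\sum_j\eps_ja_{ij}|\le\kappa\sqrt m$.

\begin{Lemma}\label{davie}
There are $c_1>0$ and a separable Banach space $W$ with the following property.
For each $k\in\N$ there are a finite-dimensional subspace $V\subset W$ and a
linear contraction $e:W\to\ell_\infty^{3\cdot2^k}$, isometric on $V$, such that
every finite-rank operator $T:W\to W$ which is the identity on $V$ satisfies
$\|T\|\ge c_12^{k/2}$.
\end{Lemma}

\begin{proof}
Let $\Gamma_k=(\Z/2\Z)^k$, with characters $\chi_\xi(g)=(-1)^{\xi\cdot g}$ for
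$\xi\in\Gamma_k$. For $A\subset\Gamma_k$ put $\widehat A=\sum_{\xi\in A}\chi_\xi$.
We define sets $A_k\subset\Gamma_k$ by induction, starting with $A_1=\{1\}$.
Given $A_k$, Spencer's theorem provides $f:A_k\to\Z/2\Z$ with
$|\sum_{\xi\in A_k}(-1)^{f(\xi)}\chi_\xi|\le\kappa2^{k/2}$ on $\Gamma_k$. We set
$$\xi'=(\xi,f(\xi))\in\Gamma_{k+1},\qquad A_k'=\{\xi':\xi\in A_k\},\qquad
A_{k+1}=\Gamma_{k+1}\setminus A_k' .$$
Then $n_k=|A_k|\ge2^{k-1}$. The values $\widehat{A_k'}(g,1)$ are controlled by
the choice of $f$. Also $\widehat{A_k'}(g,0)=\widehat{A_k}(g)$, and
$\widehat{A_{k+1}}=-\widehat{A_k'}$ away from $0$. So, by induction,
\begin{equation}\label{flat}
|\widehat{A_{k+1}}(h)|=|\widehat{A_k'}(h)|\le\kappa2^{k/2}
\qquad(h\in\Gamma_{k+1},\ h\ne0).
\end{equation}
Using Spencer's theorem again, choose signs $(\eps_\xi)_{\xi\in A_k}$ with
$|\sum_\xi\eps_\xi\chi_{\xi'}|\le\kappa2^{(k+1)/2}$ on $\Gamma_{k+1}$. Since
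$\chi_\xi(g)\chi_{\xi'}(h)=\chi_{\xi'}(h+(g,0))$, we have
\begin{equation}\label{cross}
\Big|\sum_{\xi\in A_k}\eps_\xi\chi_\xi(g)\chi_{\xi'}(h)\Big|
\le\kappa2^{(k+1)/2}\qquad(g\in\Gamma_k,\ h\in\Gamma_{k+1}).
\end{equation}

For $\xi\in A_k$ let $w_\xi\in c_0(\bigsqcup_j\Gamma_j)$ be equal to $\chi_\xi$
on $\Gamma_k$, to $\eps_\xi\chi_{\xi'}$ on $\Gamma_{k+1}$ and to $0$ elsewhere.
Let $W$ be the closed span of all these vectors. By orthogonality of the
characters, the biorthogonal functional of $w_\xi$ on $W$ has two expressions,
$$w_\xi^*(x)=\mathbb E_{g\in\Gamma_k}\chi_\xi(g)x(g)
=\eps_\xi\,\mathbb E_{h\in\Gamma_{k+1}}\chi_{\xi'}(h)x(h).$$
For an operator $T$ on $W$ put
$\tr_kT=n_k^{-1}\sum_{\xi\in A_k}w_\xi^*(Tw_\xi)$. Then
$\tr_{k+1}T-\tr_kT=\mathbb E_{h\in\Gamma_{k+1}}(T\phi_h)(h)$, where
$$\phi_h=\frac1{n_{k+1}}\sum_{\zeta\in A_{k+1}}\chi_\zeta(h)w_\zeta
-\frac1{n_k}\sum_{\xi\in A_k}\eps_\xi\chi_{\xi'}(h)w_\xi .$$
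On $\Gamma_k$ and $\Gamma_{k+2}$ we estimate $\phi_h$ by \eqref{cross}. At
$g\in\Gamma_{k+1}$ its value is
$n_{k+1}^{-1}\widehat{A_{k+1}}(g+h)-n_k^{-1}\widehat{A_k'}(g+h)$, which is $0$
for $g=h$ and is estimated by \eqref{flat} otherwise. Altogether
$\|\phi_h\|\le5\kappa2^{-k/2}$, and so
$$|\tr_{k+1}T-\tr_kT|\le5\kappa2^{-k/2}\|T\| .$$

If $T=x^*\otimes x$, then $|\tr_jT|\le\|x^*\|\max_{\Gamma_j}|x|$, which tends to
$0$. Hence every finite-rank $T$ satisfies $\tr_jT\to0$, and therefore
$|\tr_kT|\le20\kappa2^{-k/2}\|T\|$. Now let $V$ be the span of
$\{w_\xi:\xi\in A_k\}$ and $e$ the restriction to $\Gamma_k\sqcup\Gamma_{k+1}$.
If $T$ is the identity on $V$, then $\tr_kT=1$, and the lemma follows.
\end{proof}

\subsection{A lifting Proposition}

Godefroy and Kalton \cite{GK} showed that a quotient map onto a separable space
has a linear right inverse as soon as it has a Lipschitz one. The next result
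says that, when the kernel is finite-dimensional, it suffices to lift a single
Lipschitz map defined on a subset of $\R^4$. We write $|s-s'|$ for the distance
in $\ell_\infty^4$.

\begin{Proposition}\label{lifting}
Let $Z\ne\{0\}$ be a separable Banach space. There are a bounded set
$S\subset\ell_\infty^4$ and a $2$-Lipschitz map $\omega:S\to Z$ with the
following property. Let $E$ be a finite-dimensional space and $\NN$ an
equivalent norm on $Z\times E$. Let $g:S\to E$ be such that $(\omega,g)$ is
$L$-Lipschitz for $\NN$. Then there is a bounded linear map $T:Z\to E$ with
$\NN(z,Tz)\le2L\|z\|$ for all $z\in Z$.
\end{Proposition}

Two ideas in the proof come from \cite{O1}. One is to displace sheets along
periodic patterns that recur at infinitely many scales. The other is to study a
map on these sheets near a lexicographically extremal derivative. In \cite{O1}
the patterns consist of planar strips which all cross each other, and the
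conclusion is a packing obstruction. We use three-dimensional patterns, which
let us prescribe an arbitrary graph of crossings.

\begin{proof}
Let $Z_0=\{z_1,z_2,\dots\}$ be a countable dense $\mathbb Q$-linear subspace of
$Z$. We write $i\sim k$ if $\|z_i-z_k\|\le1$.

\smallskip\noindent\emph{The patterns.} Fix $(n,\alpha,\beta)\in\N^3$ and put
$R=1+2\max_{i\le n}\|z_i\|$. For $i,k\le n$ let $\zeta_i=i(R+2)$ and consider
the periodic open subsets of $\R$
\begin{align*}
I_k&=(0,\alpha)+k(\alpha+R)+n(\alpha+R)\Z,\\
J_0&=(-1,1)+(\beta+2R+2)\Z,\\
J&=(R+1,R+1+\beta)+(\beta+2R+2)\Z,\\
K_i&=(-1,1)+\zeta_i+n(R+2)\Z .
\end{align*}
Distinct sets $I_k$ are at distance at least $R$ from each other. The same is
true of distinct sets $K_i$, and of $J_0$ and $J$. The pattern
$(n,\alpha,\beta)$ consists of $2n+1$ \emph{pieces} $\pi$. Each piece has an
open domain $U_\pi\subset\R^3$, a height $h_\pi$ and a label $z_\pi\in Z$, as
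follows.
\begin{itemize}
\item The \emph{base} has domain $\R^3$, height $0$ and label $0$.
\item The $i$th \emph{comb} has domain
$\big((\R\times J_0)\cup\bigcup_{k\le n,\,k\sim i}(I_k\times\R)\big)\times K_i$,
height $R$ and label $z_i$.
\item The $k$th \emph{pillar} has domain $I_k\times J\times\R$, height $R+1$ and
label $z_k$.
\end{itemize}
The domains are invariant under the lattice $\Lambda\subset\R^3$ given by the
three periods. Any two labels differ by at most $R$. The sets
$U_\pi\times\{h_\pi\}$ are at mutual distance at least $R$, except for the $i$th
comb and the $k$th pillar when $i\sim k$, which are at distance $1$. Hence, for
distinct pieces $\pi,\pi'$ and for $p\in U_\pi$, $p'\in U_{\pi'}$,
\begin{equation}\label{sep}
\max\{\|p-p'\|_\infty,|h_\pi-h_{\pi'}|\}\ge\max\{1,\|z_\pi-z_{\pi'}\|\}.
\end{equation}

\smallskip\noindent\emph{The set $S$.} Take a sequence of patterns in which
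every triple $(n,\alpha,\beta)$ occurs infinitely often, and let $R_j$ be the
value of $R$ for the $j$th pattern. Choose $r_j>0$ with
$\sum_{l>j}r_l(R_l+1)\le r_j/4$ for all $j$. An \emph{address} is a sequence
$\sigma=(\sigma_j)$, where $\sigma_j$ is a piece of the $j$th pattern and is the
base for all but finitely many $j$. Put
$$U_\sigma=(0,1)^3\cap\bigcap_jr_jU_{\sigma_j},\qquad
h_\sigma=\sum_jr_jh_{\sigma_j},\qquad z_\sigma=\sum_jr_jz_{\sigma_j}.$$
Each $U_\sigma$ is open. We define $S=\bigcup_\sigma U_\sigma\times\{h_\sigma\}$
and $\omega(p,h_\sigma)=z_\sigma$. Suppose that $\sigma$ and $\sigma'$ first
differ at $j$, and let $\Delta=\max\{1,\|z_{\sigma_j}-z_{\sigma_j'}\|\}$. By
\eqref{sep} and the choice of the $r_l$, the sets $U_\sigma\times\{h_\sigma\}$
and $U_{\sigma'}\times\{h_{\sigma'}\}$ are at distance at least
$\frac34r_j\Delta$, while $\|z_\sigma-z_{\sigma'}\|\le\frac54r_j\Delta$. So
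$\omega$ is well defined and $2$-Lipschitz.

\smallskip\noindent\emph{Blowing up.} Let $E$, $\NN$ and $g$ be as in the
statement, and equip $E$ with a Euclidean norm $|\cdot|$. The maps
$g_\sigma=g(\cdot,h_\sigma):U_\sigma\to E$ are uniformly Lipschitz. Let
$\K\subset E^3$ be the closed convex hull of their derivatives, taken over all
$\sigma$ and all points of differentiability. This set is compact and nonempty.

We claim that, for every $A\in\K$ and every pattern, there are
$\Lambda$-periodic locally Lipschitz maps $\phi_\pi:U_\pi\to E$ such that

\smallskip
\noindent(a) $\phi_\pi=0$ when $\pi$ is the base,

\noindent(b) $A+D\phi_\pi\in\K$ almost everywhere,

\noindent(c) $\NN\big(z_\pi-z_{\pi'},\phi_\pi(p)-\phi_{\pi'}(p)\big)
\le L|h_\pi-h_{\pi'}|$ for all $p\in U_\pi\cap U_{\pi'}$.
\smallskip

By (a) and (c), such maps are bounded by a constant $B$ which depends on $n$ but
not on $A$, $\alpha$ or $\beta$. By (b) they are uniformly Lipschitz on convex
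subsets of their domains. The three conditions are preserved by convex
combinations of the pairs $(A,(\phi_\pi))$, by translations from $\Lambda$, and
by locally uniform limits (for (b), mollify and use that $\K$ is closed and
convex). So, by the Arzel\`a--Ascoli theorem, we need only consider
$A=Dg_\sigma(p_0)$. We may also ignore periodicity, which is recovered by
averaging the translates over large boxes of $\Lambda$ and taking a limit.

Let $j$ run through the indices at which the given pattern occurs and
$\sigma_j$ is the base. Let $\sigma^\pi$ be the address obtained from $\sigma$
by changing $\sigma_j$ to $\pi$. Take $q_j\in\Lambda$ at bounded distance from
$p_0/r_j$ and put
$$\phi_\pi^j(p)=\frac1{r_j}\Big(g_{\sigma^\pi}\big(r_j(q_j+p)\big)-g_\sigma(p_0)
-A\big(r_j(q_j+p)-p_0\big)\Big).$$
On any bounded part of the domains $U_\pi$, these maps are defined and satisfy
(b) and (c) for large $j$. When $\pi$ is the base they tend to $0$ locally
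uniformly, because $g_\sigma$ is differentiable at $p_0$. The limit of a
subsequence therefore satisfies (a), (b) and (c), which proves the claim.

\smallskip\noindent\emph{Rigidity.} We now choose $A=(a_1,a_2,a_3)\in\K$. Let
$a_1$ have maximal norm among the first coordinates of elements of $\K$, and put
$\K_2=\{(y_2,y_3):(a_1,y_2,y_3)\in\K\}$. Let $a_2$ have maximal norm among the
first coordinates of elements of $\K_2$, and put
$\K_3=\{y_3:(a_2,y_3)\in\K_2\}$. Let $a_3$ have maximal norm in $\K_3$. We use
three times the following observation, obtained by integrating $|a+\psi'|^2$
over a period.

\smallskip\noindent$(*)$ \emph{A periodic Lipschitz map $\psi:\R\to E$ with
$|a+\psi'|\le|a|$ almost everywhere is constant.}

\smallskip Fix $n$ and take the maps $\phi_\pi$ for the pattern
$(n,\alpha,\beta)$. By (b) and $(*)$, applied on almost every line, the map of
the $i$th comb does not depend on $p_1$ on $\R\times J_0\times K_i$. Let
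$\gamma_i$ be its value on the line $\R\times\{0\}\times\{\zeta_i\}$.

For each $k$, average in $p_1$ over one component of $I_k$. The $k$th pillar
gives a map $\psi_k$ on $J\times\R$, and for $i\sim k$ the $i$th comb gives a
map $\psi_{ik}$ on $\R\times K_i$. We have $\psi_{ik}(0,\zeta_i)=\gamma_i$ and,
by (c),
\begin{equation}\label{edge}
\NN(z_i-z_k,\psi_{ik}-\psi_k)\le L\quad\text{on }J\times K_i .
\end{equation}
The averages of $\partial_1\phi_\pi$ have norm at most $2B/\alpha$. So, by (b),
for each of these maps $\psi$ the pair $(a_2+\partial_2\psi,a_3+\partial_3\psi)$
belongs almost everywhere to
$$\{(y_2,y_3):(y_1,y_2,y_3)\in\K\text{ for some }y_1\text{ with }
|y_1-a_1|\le2B/\alpha\}.$$
These compact convex sets decrease to $\K_2$ as $\alpha\to\infty$, whereas the
domains and the periods of the maps $\psi$ do not depend on $\alpha$. We pass to
the limit along a subsequence and keep the same notation. Now
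$(a_2+\partial_2\psi,a_3+\partial_3\psi)\in\K_2$ almost everywhere, and $(*)$
shows that $\psi_{ik}$ does not depend on $p_2$. Thus \eqref{edge} gives
$$\NN\big(z_i-z_k,\gamma_i-\psi_k(p_2,\zeta_i)\big)\le L
\qquad(i\sim k,\ p_2\in J).$$

Next, average $\psi_k$ in $p_2$ over one component of $J$ and let
$\beta\to\infty$ along a subsequence. In the same way we obtain periodic maps
$\chi_k:\R\to E$ with $a_3+\chi_k'\in\K_3$ almost everywhere. By $(*)$ each
$\chi_k$ is a constant $b_k$. Hence the limiting vectors $\gamma_i$ satisfy
$\NN(z_i-z_k,\gamma_i-b_k)\le L$ whenever $i\sim k$. Since $k\sim k$, we
conclude that
$$\NN(z_i-z_k,\gamma_i-\gamma_k)\le2L\qquad(i,k\le n,\ i\sim k).$$

\smallskip\noindent\emph{Linearization.} We may normalize $\gamma_1=0$. Any two
points of $Z_0$ are joined by a finite chain in $Z_0$ with steps of length at
most $1$, so each $\gamma_i$ stays bounded as $n\to\infty$. A diagonal argument
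gives $\gamma:Z_0\to E$ with
$$\NN\big(z-z',\gamma(z)-\gamma(z')\big)\le2L\quad\text{whenever }\|z-z'\|\le1 .$$
For $z\in Z_0$, let $Tz$ be the value of a fixed invariant mean of the abelian
group $Z_0$ on the bounded map $z'\mapsto\gamma(z'+z)-\gamma(z')$. Then $T$ is
additive, hence $\mathbb Q$-linear, and $\NN(z,Tz)\le2L$ for $\|z\|\le1$. It
extends by continuity to the required operator on $Z$.
\end{proof}

\subsection{Proof of Theorem \ref{lower}}

By decreasing $c$ we may assume that $N\ge10$. Let $k$ be the largest integer
such that $m=3\cdot2^k$ satisfies $m+4\le N$, and take $W$, $V$ and $e$ from
Lemma \ref{davie}. Let $q:W\to Z=W/V$ be the quotient map and $j:Z\to W$ a
bounded linear right inverse of $q$. Take $S$ and $\omega$ from Proposition
\ref{lifting} and put $\varrho=2(1+\|j\|)\diam S$. We define $M$ as the closure
in $\ell_\infty^m\oplus_\infty\ell_\infty^4\subset\ell_\infty^N$ of the bounded
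set of points
$$[v,s]=\big(e(j\omega(s)+v),\,s\big),\qquad s\in S,\ v\in V,\
\|v\|\le\varrho+1 .$$

Consider $x=j\omega(s)+v$ and $x'=j\omega(s')+v'$. Since
$\|q(x-x')\|\le2|s-s'|$, there is $u\in V$ with $\|x-x'-u\|\le2|s-s'|$. As $e$
is isometric on $V$, we have $\|u\|\le\|e(x-x')\|+2|s-s'|$, whence
$\|x-x'\|\le\|e(x-x')\|+4|s-s'|$. So the formula $F([v,s])=j\omega(s)+v$ defines
a $5$-Lipschitz map $F:M\to W$.

Assume that $\F(M)$ has the $\lambda$-BAP, where $\lambda\ge1$, and let
$\eps>0$. Composing the linearization of $F-F(0)$ with a suitable finite-rank
operator, we get a finite-rank map $G:M\to W$ with $\Lip(G)\le5\lambda$ and
$\|G-F\|\le\eps$ on $M$. Let $E\subset W$ be a finite-dimensional space
containing $V$ and $G(M)$. Let $\rho$ be a $C^1$ probability density on $V$,
independent of $\eps$ and supported in the unit ball. Define $g:S\to E$ by
$$g(s)=\int_V\big(G([v,s])-v\big)\rho(v)\,dv .$$

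Given $s,s'\in S$, choose $v_0\in V$ with
\begin{equation}\label{v0}
\|j(\omega(s)-\omega(s'))+v_0\|\le2|s-s'| .
\end{equation}
Then $\|v_0\|\le2(1+\|j\|)|s-s'|\le\varrho$. A change of variable shows that
\begin{align*}
g(s)-g(s')+v_0&=\int_V\big(G([v+v_0,s])-G([v,s'])\big)\rho(v)\,dv\\
&\quad-\int_V(G-F)([v,s])\,\big(\rho(v-v_0)-\rho(v)\big)\,dv .
\end{align*}
By \eqref{v0}, the points $[v+v_0,s]$ and $[v,s']$ are at distance at most
$2|s-s'|$, so the first integral has norm at most $10\lambda|s-s'|$. The second
has norm at most $\eps C_\rho\|v_0\|$, where $C_\rho$ depends only on $\rho$.
This is at most $|s-s'|$ if $\eps$ was chosen small enough. Hence
\begin{equation}\label{g}
\|g(s)-g(s')+v_0\|\le11\lambda|s-s'| .
\end{equation}

The formula
$$\NN(z,y)=\min_{v\in V}\max\big\{\|jz+v\|,\ \lambda^{-1}\|y+v\|\big\}$$
defines an equivalent norm on $Z\times E$, for which $(\omega,g)$ is
$11$-Lipschitz by \eqref{v0} and \eqref{g}. Proposition \ref{lifting} gives a
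linear map $T:Z\to E$ with $\NN(z,Tz)\le22\|z\|$. Put
$$\widetilde Tx=Tqx+x-jqx\qquad(x\in W).$$
This operator takes its values in $E$ and is the identity on $V$. If
$\|x\|\le1$ and $z=qx$, there is $v\in V$ with $\|jz+v\|\le22$ and
$\|Tz+v\|\le22\lambda$. Then
$$\|\widetilde Tx\|=\|(Tz+v)+x-(jz+v)\|\le22\lambda+23\le45\lambda .$$
Lemma \ref{davie} now yields $45\lambda\ge c_12^{k/2}$. Since
$N<6\cdot2^k+4\le8\cdot2^k$, the proof of Theorem \ref{lower} is complete.\qed

\medskip\noindent{\bf Remarks.}

1) Splitting a cube into $4^N$ half-open cubes shows that every subset of
$\ell_\infty^N$ has doubling constant at most $4^N$. So, by Corollary
\ref{hilbert} and Theorem \ref{lower}, the least $\lambda$ such that $\F(M)$ has
the $\lambda$-BAP for all subsets $M$ of spaces with the RNP satisfying
$D(M)\le D$ is of the exact order $\sqrt{\log D}$.

2) For arbitrary metric spaces with $D(M)\le D$ we have only shown that the
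corresponding constant lies between $c\sqrt{\log D}$ and $\log_2D$. By the
argument of \cite{LP}, a lower bound of larger order would also be a lower bound
for the extension of Banach space valued Lipschitz maps from doubling spaces. We
do not know either the least dimension of a normed space containing a set whose
free space fails the MAP. By Corollary \ref{hilbert} it is at least $3$.

\begin{thebibliography}{99}

\bibitem{AM} G. Alberti and A. Marchese, On the differentiability of Lipschitz
functions with respect to measures in the Euclidean space, \emph{Geom. Funct.
Anal.} 26 (2016), 1--66.

\bibitem{AGPP} R. J. Aliaga, C. Gartland, C. Petitjean and A. Proch\'azka,
Purely 1-unrectifiable metric spaces and locally flat Lipschitz functions,
\emph{Trans. Amer. Math. Soc.} 375 (2022), 3529--3567.

\bibitem{BBS} G. Bouchitt\'e, G. Buttazzo and P. Seppecher, Energies with
respect to a measure and applications to low dimensional structures,
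\emph{Calc. Var. Partial Differential Equations} 5 (1997), 37--54.

\bibitem{Da} A. Dalet, Free spaces over some proper metric spaces,
\emph{Mediterr. J. Math.} 12 (2015), 973--986.

\bibitem{Dv} A. M. Davie, The approximation problem for Banach spaces,
\emph{Bull. London Math. Soc.} 5 (1973), 261--266.

\bibitem{DU} J. Diestel and J. J. Uhl, \emph{Vector Measures}, Amer. Math. Soc.,
1977.

\bibitem{G} G. Godefroy, A survey on Lipschitz-free Banach spaces,
\emph{Comment. Math.} 55 (2015), 89--118.

\bibitem{GK} G. Godefroy and N. J. Kalton, Lipschitz-free Banach spaces,
\emph{Studia Math.} 159 (2003), 121--141.

\bibitem{GO} G. Godefroy and N. Ozawa, Free Banach spaces and the approximation
properties, \emph{Proc. Amer. Math. Soc.} 142 (2014), 1681--1687.

\bibitem{H} J. Heinonen, \emph{Lectures on Analysis on Metric Spaces}, Springer,
2001.

\bibitem{JPPQ} M. Jung, C. Petitjean, A. Proch\'azka and A. Quilis, Affine
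approximation in finite Nagata dimension and applications to Lipschitz-free
spaces, arXiv:2606.11723.

\bibitem{KS} M. I. Kadec and M. G. Snobar, Some functionals over a compact
Minkowski space, \emph{Math. Notes} 10 (1971), 694--696.

\bibitem{K} N. J. Kalton, Spaces of Lipschitz and H\"older functions and their
applications, \emph{Collect. Math.} 55 (2004), 171--217.

\bibitem{LP} G. Lancien and E. Perneck\'a, Approximation properties and Schauder
decompositions in Lipschitz-free spaces, arXiv:1207.1583.

\bibitem{LS} U. Lang and T. Schlichenmaier, Nagata dimension, quasisymmetric
embeddings, and Lipschitz extensions, \emph{Int. Math. Res. Not.} (2005),
3625--3655.

\bibitem{LN} J. R. Lee and A. Naor, Extending Lipschitz functions via random
metric partitions, \emph{Invent. Math.} 160 (2005), 59--95.

\bibitem{LR} T. Leighton and S. Rao, Multicommodity max-flow min-cut theorems
and their use in designing approximation algorithms, \emph{J. ACM} 46 (1999),
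787--832.

\bibitem{O1} OpenAI, A doubling Hilbert subset with no finite-dimensional
bi-Lipschitz embedding, preprint (2026), \texttt{github.com/openai/math}.

\bibitem{O2} OpenAI, A uniformly discrete counterexample to bounded
approximation in Lipschitz-free spaces, preprint (2026),
\texttt{github.com/openai/math}.

\bibitem{PS} E. Perneck\'a and R. J. Smith, The metric approximation property
and Lipschitz-free spaces over subsets of $\R^N$, arXiv:1501.07036.

\bibitem{Sc} A. Schioppa, Derivations and Alberti representations, \emph{Adv.
Math.} 293 (2016), 436--528.

\bibitem{ST} R. J. Smith and F. Talimdjioski, Lipschitz-free spaces over
manifolds and the metric approximation property, arXiv:2206.04953.

\bibitem{Sp} J. Spencer, Six standard deviations suffice, \emph{Trans. Amer.
Math. Soc.} 289 (1985), 679--706.

\bibitem{W} N. Weaver, \emph{Lipschitz Algebras}, second edition, World
Scientific, 2018.

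\end{thebibliography}

\end{document}
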